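\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ex}{\mathsf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\sX}{\mathsf X}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The oscillating term for pseudo-relativistic atoms]{The oscillating term in the energy of large pseudo-relativistic atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
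We determine the ground state energy of a neutral atom with kinetic energy $\sqrt{p^2c^2+m^2c^4}-mc^2$ up to an error $o(Z^{3/2})$, uniformly for $0\le Z\alpha\le 2/\pi$. After the Thomas-Fermi, Scott and Dirac-Schwinger terms comes an explicit oscillating sum of order $Z^{3/2}$, which does not depend on $Z\alpha$. For $\alpha=0$ this proves a conjecture of Fefferman and Seco. At the critical value $Z\alpha=2/\pi$ the term of order $Z^{5/3}$ is also new.
\end{abstract}

\maketitle

\section{Introduction and results}

An atom with nuclear charge $Z$ and $N$ electrons is described, in atomic units, by
\[
H_{\rm rel}=\sum_{i=1}^N\Big\{T_\alpha(p_i)-\frac{Z}{|x_i|}\Big\}+\sum_{i<j}\frac1{|x_i-x_j|},
\qquad T_\alpha(p)=\sqrt{\alpha^{-2}p^2+\alpha^{-4}}-\alpha^{-2}.
\]
Here $p=-i\nabla$, $\alpha$ is the fine structure constant, and $T_0(p)=p^2/2$. The operator acts on $\bigwedge^NL^2(\R^3,\C^2)$. It is bounded below exactly when $\delta=Z\alpha\le2/\pi$ \cite{He}, and we then take its Friedrichs extension. The bottom of its spectrum is denoted by $E_N(Z,\delta)$.

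S\o rensen \cite{So} proved that for fixed $N/Z$ and $\delta$ this energy is the Thomas-Fermi energy up to $o(Z^{7/3})$. For $N\ge Z$ we write the latter as $-C_{\rm TF}Z^{7/3}$. The next term, the Scott correction $2\mathcal S(\delta)Z^2$, was obtained by Solovej, S\o rensen and Spitzer \cite{SSS} and by Frank, Siedentop and Warzel \cite{FSW}. Ivrii \cite{Iv1} reduced the remainder to $O(Z^{5/3})$. For $\delta<2/\pi$ he also found the term of order $Z^{5/3}$, with a remainder $O(Z^{5/3-a})$ for some small $a>0$. For $\alpha=0$ the three-term expansion is due to Fefferman and Seco \cite{FS1}. They conjectured a fourth, oscillating term, which was analysed by C\'ordoba, Fefferman and Seco \cite{CFS}; see also Englert and Schwinger \cite{ES}, and the review \cite[Section 1.4]{FMS}. To our knowledge it has not been derived from the many-body problem, even for $\alpha=0$.

Let $w$ be the Thomas-Fermi potential of the neutral atom of charge one. It is the positive radial solution of $\Delta w=\frac4{3\pi}(2w)^{3/2}$ on $\R^3\setminus\{0\}$ with $|x|w\to1$ at the origin and $w\to0$ at infinity. Put $V(x)=Z^{4/3}w(Z^{1/3}x)$. For $\ell=0,1,2,\dots$ and $L=\ell+\frac12$ let
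\[
I_\ell=\frac1\pi\int\Big(2V(r)-\frac{L^2}{r^2}\Big)^{1/2}dr,\qquad
\tau_\ell=\frac1\pi\int\Big(2V(r)-\frac{L^2}{r^2}\Big)^{-1/2}dr,
\]
where we integrate over the set on which the bracket is positive. Define
\begin{align}
\Psi(Z)&=\sum_{\ell:\,I_\ell>0}\frac{2\ell+1}{\tau_\ell}\,\mu(I_\ell),\qquad \mu(s)=\dist(s,\mathbb Z)^2-\frac1{12},\label{Psi}\\
C_{\rm DS}(\delta)&=\frac{11}{9\pi^3}\int_{\R^3}w^2\,dx-\frac{\delta^2}{56\pi^2}\int_{\R^3}\Big\{\Big(\frac2{|x|}\Big)^{7/2}-(2w)^{7/2}\Big\}dx.\notag
\end{align}
We prove the following.

\begin{thm}\label{main}
Let $\lambda\ge1$. As $Z\to\infty$, uniformly in $\delta\in[0,2/\pi]$ and in the integers $N\in[Z,\lambda Z]$,
\[
E_N(Z,\delta)=-C_{\rm TF}Z^{7/3}+2\mathcal S(\delta)Z^2-C_{\rm DS}(\delta)Z^{5/3}+\Psi(Z)+O\big(Z^{31/21}(\log Z)^C\big),
\]
where $\mathcal S$ is the Scott function of \cite{SSS} and $C$ is a constant.
\end{thm}

Note that $\frac{31}{21}=\frac32-\frac1{42}$. Together with the bounds on the oscillating sum in \cite{CFS}, the theorem gives the exact order of the remainder after three terms.

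\begin{cor}\label{sharp}
For every $\delta\in[0,2/\pi]$, with $Z$ running through the integers,
\[
0<\limsup_{Z\to\infty}Z^{-3/2}\big|E_Z(Z,\delta)+C_{\rm TF}Z^{7/3}-2\mathcal S(\delta)Z^2+C_{\rm DS}(\delta)Z^{5/3}\big|<\infty .
\]
\end{cor}

We do not claim that the exponent $31/21$ is optimal. Positive ions, which are included in \cite{So} and \cite{Iv1}, are not treated. Our proof uses the smoothness of the neutral Thomas-Fermi potential, and a computer-assisted inequality of Fefferman and Seco \cite{FS2} which concerns that potential only.

\section{Organisation of the paper}

In Section~\ref{red} the theorem is reduced to three propositions. The first says that the indirect Coulomb energy is Dirac's exchange energy up to an error $Z^{13/9}$ times logarithms. It is proved in Sections~\ref{loc} and~\ref{exch}. Like Bach \cite{Ba} and Graf and Solovej \cite{GS}, we write the repulsion as a superposition of fluctuations of local particle numbers, by the decomposition of Fefferman and de la Llave \cite{FdL}. The gain over these works comes from bounding particle-hole operators by the excess energy, rather than by the number of excited particles. This idea is known from the homogeneous Fermi gas \cite{HPR}; see also \cite{FLLS}. We use a local form of it. The repulsion near the nucleus is handled with bounded one-particle potentials only, so the critical coupling needs no separate argument.

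The other two propositions concern the one-particle operator $T_\alpha-V$. We turn on the screening continuously, starting from the Coulomb potential, and follow each eigenvalue. A hypervirial identity \cite{Hi} shows that the Bohr-Sommerfeld action, with the correction of Dunham \cite{Du} and a relativistic one, is almost conserved along the way. This takes up Sections~\ref{orb}--\ref{eig}. As in \cite{SSS,FSW}, the Coulomb eigenvalues are never needed exactly. The eigenvalues are summed in Section~\ref{sum}. In Section~\ref{dens} the density is estimated by van der Corput's method, whose use for atoms goes back to \cite{FS1,CFS}. Two auxiliary proofs are placed in the appendices.

Throughout, $Z$ is large, and constants $c,C$ depend at most on $\lambda$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. We write $A\lessapprox B$, or $A=O^*(B)$, if $|A|\le C(\log Z)^CB$. A density matrix is a trace class operator $0\le\gamma\le1$, and $\rho_\gamma$ is its density. We shall often use that
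\begin{equation}\label{kin}
T_\alpha+\tfrac12\alpha^2T_\alpha^2=\tfrac12p^2 .
\end{equation}
It implies $T_\alpha^{-1}\le2p^{-2}+\alpha^2/2$, which can be written as
\begin{equation}\label{pade}
(\psi,T_\alpha\psi)\ge\tfrac12\|\nabla\phi\|^2+2\alpha^{-2}\|\psi-\phi\|^2,\qquad \phi=(1+\alpha^2p^2/4)^{-1}\psi .
\end{equation}

\section{Reduction to a one-particle problem}\label{red}

Let $\varrho=(2V)^{3/2}/3\pi^2$ and $D(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}dx\,dy$. By Thomas-Fermi theory \cite{LS,Li}, $\int\varrho=Z$,
\[
V=\frac Z{|x|}-\varrho*\frac1{|x|}\asymp\frac{Z}{|x|(1+Z^{1/3}|x|)^3},\qquad
-C_{\rm TF}Z^{7/3}=-\frac1{15\pi^2}\int(2V)^{5/2}-D(\varrho).
\]
Let $H_1=T_\alpha-V$ on $L^2(\R^3,\C^2)$, and let $\Sigma$ be the sum of its negative eigenvalues. The \emph{excess energy} of a density matrix is $\ex(\gamma)=\Tr H_1\gamma-\Sigma\ge0$.

Fix a radial $f\ge0$ in $C_0^\infty(B(0,1))$ and put $f_{z,r}(x)=f((x-z)/r)$. By scaling, $f$ can be normalised so that
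\[
\frac1{|x-y|}=\int_0^\infty\!\!\int f_{z,r}(x)f_{z,r}(y)\,\frac{dz\,dr}{r^5}.
\]
For a normalised $N$-particle function $\psi$ with one-particle density matrix $\gamma$, put
\[
F=\sum_if_{z,r}(x_i),\qquad \bar F=\int f_{z,r}\,\varrho,\qquad
\cX(z,r)=\frac12\Big\langle(F-\bar F)^2-\sum_if_{z,r}(x_i)^2\Big\rangle_\psi .
\]
Expanding the square gives
\begin{equation}\label{split}
\av{H_{\rm rel}}_\psi=\Sigma+\ex(\gamma)-D(\varrho)+\iint\cX\,\frac{dz\,dr}{r^5}.
\end{equation}

\begin{prop}\label{P1}
{\rm(i)} Let $\psi$ be smooth and compactly supported, with $N\le\lambda Z$ and $\av{H_{\rm rel}}_\psi\le\Sigma-D(\varrho)$. Then
\[
\iint\cX\,\frac{dz\,dr}{r^5}\ge-\pi^{-3}\int V^2-O^*(Z^{13/9}).
\]
{\rm(ii)} Let $\gamma$ be the projection onto at most $Z$ eigenfunctions of $H_1$, with $\ex(\gamma)\lesssim Z^{5/3}$. Then, with spins summed over,
\[
{\rm Ex}(\gamma):=\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy\ge\pi^{-3}\int V^2-O^*(Z^{13/9}).
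\]
\end{prop}

\begin{prop}\label{P2}
There is a number $s(\delta)$, independent of $Z$, such that
\begin{multline*}
\Sigma=-\frac1{15\pi^2}\int(2V)^{5/2}+s(\delta)Z^2-\frac2{9\pi^3}\int V^2\\
+\frac{\alpha^2}{56\pi^2}\int\Big\{\Big(\frac{2Z}{|x|}\Big)^{7/2}-(2V)^{7/2}\Big\}+\Psi(Z)+O^*(Z^{4/3}).
\end{multline*}
\end{prop}

\begin{prop}\label{P3}
There is a projection $\gamma$ onto at most $Z$ eigenfunctions of $H_1$ with $\ex(\gamma)\lessapprox Z^{13/9}$ and $D(\rho_\gamma-\varrho)\lessapprox Z^{31/21}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
The Slater determinant belonging to the projection in Proposition~\ref{P3} has energy
\[
\Sigma+\ex(\gamma)-D(\varrho)+D(\rho_\gamma-\varrho)-{\rm Ex}(\gamma).
\]
It is an allowed trial function also for $\delta=2/\pi$. Indeed, by \eqref{crit} below the form norm of $H_1$ controls the $L^{12/5}$-norm, so the orbitals can be approximated by smooth ones. Since $E_N$ is non-increasing in $N$, this gives an upper bound. A lower bound follows from \eqref{split}. With Proposition~\ref{P1} we obtain
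\[
E_N(Z,\delta)=\Sigma-D(\varrho)-\pi^{-3}\int V^2+O^*(Z^{31/21}).
\]
Now insert Proposition~\ref{P2} and rescale the integrals. Comparison with \cite[Theorem 1]{SSS} shows that $s(\delta)=2\mathcal S(\delta)$.
\end{proof}

\section{Localisation of the kinetic energy}\label{loc}

We recall three known facts. Let $\chi^2+\bar\chi^2=1$, where both functions are smooth, with gradients of size $O(1/R)$ supported in a set $S$. Then \cite{LY,So}
\begin{gather}
T_\alpha=\chi T_\alpha\chi+\bar\chi T_\alpha\bar\chi-\mathsf L,\qquad \mathsf L=\mathsf L_\chi+\mathsf L_{\bar\chi},\label{ims}\\
\mathsf L_\chi(x,y)=\frac{K_2(|x-y|/\alpha)}{4\pi^2\alpha^3|x-y|^2}\,(\chi(x)-\chi(y))^2 ,\notag
\end{gather}
where $K_2$ is the modified Bessel function. By Schur's test,
\begin{equation}\label{imserr}
\mathsf L_\chi,\ \mathsf L_{\bar\chi}\le CR^{-2}e^{-\dist(x,S)/2\alpha}.
\end{equation}
For $\alpha=0$ this is the usual IMS formula. Next, let $\alpha\nu\le2/\pi$ and $U\ge0$, with $U\le\nu/|x|+C\nu/\alpha$ for $|x|<\alpha$. The combined Daubechies-Lieb-Yau inequality \cite[Section 2.1]{SSS} states that, for every density matrix $\gamma$,
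\begin{equation}\label{dly}
\Tr(T_\alpha-U)\gamma\ge-C\nu^{5/2}\alpha^{1/2}-C\int_{|x|>\alpha}(U^{5/2}+\alpha^3U^4).
\end{equation}
Finally, for $0\le s<1/2$ there are $A_s,B_s>0$ such that \cite[Section 2.1]{SSS}
\begin{equation}\label{crit}
|p|-\frac2{\pi|x|}\ge A_s|p|^{2s}-B_s .
\end{equation}

In this section we fix a radius $Z^{-8/9}\lesssim R\lesssim Z^{-1/9}$ and put $h=(R^2V(R))^{-1/2}$, so that $h\lesssim Z^{-1/18}$. The density matrix $\gamma$ belongs to a function $\psi$ of $O(Z)$ particles, and $\ex=\ex(\gamma)$.

\begin{lemma}\label{count}
The integral of $\rho_\gamma$ over a shell $\{|x|\asymp R\}$ is $\lesssim h^{-3}+\ex/V(R)$. If $R\le Z^{-1/3}$, the same holds for the ball $\{|x|\le R\}$.
\end{lemma}

\begin{proof}
For any density matrix $\gamma'$, the operator $\chi\gamma'\chi+\bar\chi\gamma\bar\chi$ is a density matrix, so its energy is at least $\Sigma$. By \eqref{ims},
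\begin{equation}\label{glue}
\Tr\chi H_1\chi\gamma\le\Tr\chi H_1\chi\gamma'+\Tr\mathsf L\gamma+\ex .
\end{equation}
Take $\gamma'=0$, and let $\chi$ be a cut-off to the shell or the ball. By \eqref{dly},
\[
\Tr\chi(H_1-V(R))\chi\gamma\ge-CV(R)h^{-3}.
\]
Hence $\Tr\chi^2\gamma\lesssim h^{-3}+\ex/V(R)+h^2N'$, where $N'$ is the integral of $\rho_\gamma$ over a slightly larger shell or ball. The exponential tails in \eqref{imserr} are negligible, as $R/\alpha\gtrsim Z^{1/9}$. Iterate this ten times and use $h^{20}Z\lesssim1$.
\end{proof}

Now measure lengths in units of $R$ and energies in units of $V(R)$. The kinetic energy becomes $T=T_\beta(hp)$ with $\beta^2=\alpha^2V(R)\le h^2$. Choose a smooth radial function $U$ which equals the rescaled $V$ on $\frac18\le|x|\le8$ and equals $-1$ for $|x|\ge20$. We can do this with uniformly bounded derivatives, and with $|U|+|\nabla U|\ge c$. On $L^2(\R^3,\C^2)$ let
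\[
H_0=\tfrac12h^2p^2-U,\qquad P=1(H_0<0),\qquad Q=1-P,
\]
and let $A=\{\frac14\le|x|\le4\}$. We use the sharp Weyl law in the following form. For $|\tau|\le c$, the trace of $1(H_0<\tau)$ is its phase space volume up to $O(h^{-2})$ \cite[Chapter 10]{DS}. For $x,y\in A$ with $|x-y|\le c$, its kernel in each spin component is
\begin{equation}\label{weyl}
\Pi_k(x-y)+O(h^{-2}),\quad \Pi_k(s)=\int_{|\xi|<k}\frac{e^{is\cdot\xi}\,d\xi}{(2\pi)^3},\quad k=\frac1h\sqrt{2U\big(\tfrac{x+y}2\big)+2\tau}.
\end{equation}
This is H\"ormander's theorem \cite{Ho}, in the form given in \cite[Theorem 1.1]{Iv2}. In particular, for $h\le e\le c$ the projection $1(|H_0|\le e)$ has trace $O(h^{-3}e)$, and density $O(h^{-3}e)$ on $A$.

Let $\chi=1$ on $A$, with $\supp\chi\subset\{\frac18<|x|<8\}$. Put
\[
\tilde\gamma=\chi\gamma\chi+\bar\chi P\bar\chi,\qquad \vt^6=h^2+h^3\ex/V(R).
\]
We assume from now on that $\vt$ is small. Note that $h\le\vt^3$.

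\begin{lemma}\label{excess}
$\Tr\min(H_0,1)(\tilde\gamma-P)\lesssim h^{-3}\vt^6$.
\end{lemma}

\begin{proof}
Use \eqref{glue} with $\gamma'=P$, then $T\le h^2p^2/2$, the IMS formula for $H_0$, and Lemma~\ref{count}. This gives $\Tr(T-U)\tilde\gamma\le\Tr H_0P+Ch^{-3}\vt^6$.

For a lower bound let $\psi,\phi$ be one-particle functions as in \eqref{pade}. Since $U$ is bounded,
\[
(\psi,U\psi)\le(\phi,U\phi)+\beta^{-2}\|\psi-\phi\|^2+C\beta^2\|\psi\|^2 .
\]
So $(\psi,(T-U+C\beta^2)\psi)\ge(\phi,H_0\phi)+\beta^{-2}\|\psi-\phi\|^2$. Minimising over $\phi$,
\[
T-U\ge H_0(1+\beta^2H_0)^{-1}-C\beta^2\ge\min(H_0,1)-Ch^2 .
\]
Since $\Tr\tilde\gamma\lesssim h^{-3}$ by Lemma~\ref{count}, the claim follows.
\end{proof}

Let $e_j=2^jh$ for $0\le j\le j_*$, where $e_{j_*}$ is a small constant. Split $Q=\sum Q_j$ and $P=\sum P_j$ according to the ranges $|H_0|\le h$ for $j=0$, $e_{j-1}<|H_0|\le e_j$ for $0<j<j_*$, and $|H_0|>e_{j_*-1}$ for $j=j_*$. Put $\mathsf n_j=\Tr Q_j\tilde\gamma+\Tr P_j(1-\tilde\gamma)$. Lemma~\ref{excess} and the Weyl law give
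\begin{equation}\label{nj}
\sum_je_j\mathsf n_j\lesssim h^{-3}\vt^6,\qquad \mathsf n:=\sum_j\mathsf n_j\lesssim h^{-3}\vt^3 .
\end{equation}
For the second bound, treat $e_j\le\vt^3$ and $e_j>\vt^3$ separately. Since $\|Q\tilde\gamma P\|_2^2\le\mathsf n$ in the Hilbert-Schmidt norm, every bounded self-adjoint $Y$ satisfies
\begin{equation}\label{onebody}
|\Tr Y(\tilde\gamma-P)|\lesssim\|Y\|\,\mathsf n+\|QYP\|_2\,\mathsf n^{1/2}.
\end{equation}

We need a many-body state which belongs to $\tilde\gamma$. In the Fock space over two copies of $L^2(\R^3,\C^2)$, let $\tilde\psi$ be the product of $\psi$ in the first copy and the Slater determinant of $P$ in the second. Let $a(g)$ annihilate $\chi g\oplus\bar\chi g$. These operators obey the canonical anticommutation relations. If $d\Gamma$ is the second quantisation built from them, then $\av{d\Gamma(Y)}_{\tilde\psi}=\Tr Y\tilde\gamma$. For a function $g$ supported in $A$, $d\Gamma(g)$ has the same distribution in $\tilde\psi$ as $\sum g(x_i)$ has in $\psi$. Define, with a sum over spins understood,
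\[
b_x=a^*(P\delta_x)\,a(Q\delta_x),\qquad\text{so that}\qquad d\Gamma(PgQ)=\int g(x)\,b_x\,dx .
\]

\begin{lemma}\label{ph}
We have $\int_A\|b_x\tilde\psi\|^2dx\lessapprox h^{-6}\vt^6$. If $\ex=0$, then on $A$ the rescaled densities satisfy $|\rho_\gamma-\varrho|\le s_1+s_2$ with $\int s_1^2\lessapprox h^{-4}$ and $\int s_2\lessapprox h^{-1}$.
\end{lemma}

\begin{proof}
Since $PQ=0$, the two factors of $b_x$ anticommute. With obvious notation,
\[
b_x=\sum_j\big\{a^*(P_{\le j}\delta_x)\,a(Q_j\delta_x)-a(Q_{<j}\delta_x)\,a^*(P_j\delta_x)\big\}.
\]
For $x\in A$ the left factor in each product has squared norm $O(h^{-3}e_j)$. The squared norms of the right factors applied to $\tilde\psi$ integrate to at most $\mathsf n_j$. There are $O(\log Z)$ terms, so \eqref{nj} gives the first claim.

On $A$ we have $\rho_P-\varrho=O(h^{-2})$ and
\[
\rho_\gamma-\rho_P=\rho_{Q\tilde\gamma Q}-\rho_{P(1-\tilde\gamma)P}+2\operatorname{Re}\av{b_x}_{\tilde\psi}.
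\]
Moreover $\rho_{Q\tilde\gamma Q}\lessapprox\sum_j\rho_{Q_j\tilde\gamma Q_j}$, and likewise for $P$. Each of these pieces has integral at most $\mathsf n_j$. Each is $O(h^{-3}e_j)$ on $A$, except the one from $Q_{j_*}$. We put that one into $s_2$ and everything else into $s_1$, and use \eqref{nj} with $\vt^6=h^2$.
\end{proof}

\section{The exchange energy}\label{exch}

We keep the units and notation of Section~\ref{loc}. Let $\zeta\ge0$ be smooth and supported in $\frac12\le|z|\le2$, with $\sum_{j\in\mathbb Z}\zeta(2^jz)=1$ for $z\ne0$. Put
\[
r_0=\vt h,\qquad r_1=h/\vt^2\le\vt,\qquad d\varpi=\zeta(z)\,1(r_0<r<r_1)\,r^{-5}dz\,dr .
\]
Write $f$ for $f_{z,r}$, and define
\[
\mathsf k(x,y)=\int f(x)f(y)\,d\varpi,\qquad \sX=\int fPf\,d\varpi,\qquad \sX_2=\int f^2\,d\varpi .
\]
The kernel of $\sX$ is $\mathsf kP$, and $0\le\sX\le\sX_2\lesssim1/r_0$.

\begin{lemma}\label{Xlem}
We have
\[
\tfrac12\Tr\sX P=\pi^{-3}h^{-4}\int\zeta U^2+O^*(h^{-4}\vt^2),\qquad \|Q\sX P\|_2\lessapprox h^{-5/2}\vt^{1/2}.
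\]
\end{lemma}

\begin{proof}
Let $s=x-y$ and $\bar x=(x+y)/2$, and let $P^0$ be the main term in \eqref{weyl} for $\tau=0$. The kernel $\mathsf k$ vanishes for $|s|>2r_1$. For $i,j\le1$,
\[
|\nabla_{\bar x}^i\nabla_s^j\mathsf k|\lesssim(|s|+r_0)^{-1-j},\qquad
|\nabla_{\bar x}^i\nabla_s^jP^0|\lesssim h^{-3-j}(1+|s|/h)^{i-2}.
\]
Replacing $P$ by $P^0$ in $\Tr\sX P=\iint\mathsf k|P|^2$ therefore costs $O^*(h^{-3}+h^{-4}r_1^2)$. Next,
\[
\Big|\mathsf k-\frac{\zeta(\bar x)}{|s|}\Big|\lesssim\frac{1(|s|\le2r_0)}{|s|}+\frac1{r_1}+\log Z .
\]
So replacing $\mathsf k$ by $\zeta(\bar x)/|s|$ costs $O^*(h^{-6}r_0^2+h^{-3}/r_1)$. Since $\int\Pi_k(s)^2|s|^{-1}ds=k^4/4\pi^3$, the first claim follows.

Let $\sX^0$ have kernel $\mathsf kP^0$. Then $\|\sX-\sX^0\|_2^2\lesssim h^{-4}r_1$, and $\|\sX^0\|\lessapprox h^{-1}$ by Schur's test. The kernel of $[H_0,\sX^0]$ is
\[
-\big\{h^2\nabla_{\bar x}\cdot\nabla_s+U(x)-U(y)\big\}(\mathsf kP^0)=O\big(h^{-1}(|s|+r_0)^{-2}\big),
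\]
so its Hilbert-Schmidt norm is $O(h^{-3/2}\vt^{-1/2})$. Split $P$ at the energy $-\vt$. The lower part is separated from $Q$ by a spectral gap $\vt$, and the upper part has rank $O(h^{-3}\vt)$. Hence
\[
\|Q\sX^0P\|_2\le\vt^{-1}\|[H_0,\sX^0]\|_2+C\|\sX^0\|(h^{-3}\vt)^{1/2}\lessapprox h^{-5/2}\vt^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{local}
Both $-\int\cX\,d\varpi\le\pi^{-3}h^{-4}\int\zeta U^2+O^*(h^{-4}\vt^2)$ and
\[
\frac12\iint\mathsf k\,|\gamma(x,y)|^2\ge\pi^{-3}h^{-4}\int\zeta U^2-O^*(h^{-4}\vt^2).
\]
\end{lemma}

\begin{proof}
By \eqref{nj}, \eqref{onebody} and Lemma~\ref{Xlem}, $\Tr Y(\tilde\gamma-P)=O^*(h^{-4}\vt^2)$ for each of $Y=\sX$, $P\sX P$, $Q\sX Q$, $Q\sX_2Q$. On the support of $\mathsf k$ we have $\gamma=\tilde\gamma$, and
\[
\iint\mathsf k|\tilde\gamma|^2\ge\Tr\sX P+2\Tr\sX(\tilde\gamma-P).
\]
This proves the second bound.

For the first, put $B=d\Gamma(PfQ)$, $y=f-PfQ$ and $\mathsf Y=F-\bar F-B=d\Gamma(y)-\bar F$. Then
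\[
\mathsf Y^*\mathsf Y\ge[\mathsf Y^*,\mathsf Y]=d\Gamma(\mathsf c),\qquad
\mathsf c=[y^*,y]=fQf-fPf+PfPfP-QfQfQ .
\]
Thus $(\|(F-\bar F)\tilde\psi\|+\|B\tilde\psi\|)^2\ge\Tr\mathsf c\tilde\gamma$, and consequently
\[
2\cX\ge\Tr(\mathsf c-f^2)\tilde\gamma-2\|B\tilde\psi\|\,(\Tr\mathsf c\tilde\gamma)_+^{1/2}.
\]
We have $\int(\mathsf c-f^2)\,d\varpi=-2\sX+P\sX P+Q\sX Q-Q\sX_2Q$. Its trace against $P$ is $-\Tr\sX P$, and its trace against $\tilde\gamma-P$ was estimated above.

It remains to bound the product. As $\mathsf c\le f^2+Pf^2P$, we have $\int\zeta\,(\Tr\mathsf c\tilde\gamma)_+dz\lesssim r^3h^{-3}$. The Cauchy-Schwarz inequality and Lemma~\ref{ph} give
\[
\int\zeta\,\|B\tilde\psi\|^2dz\lesssim r^6\int_A\|b_x\tilde\psi\|^2dx\lessapprox r^6h^{-6}\vt^6 .
\]
So the product contributes $\lessapprox h^{-9/2}\vt^3\int_0^{r_1}r^{-1/2}dr\lesssim h^{-4}\vt^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
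We return to atomic units. Put $\mathsf x=Z^{1/3}R$. Then $h^{-4}/R=R^3V(R)^2\asymp Z^{5/3}\mathsf x(1+\mathsf x)^{-6}$. Call a dyadic radius $R$ \emph{good} if $Z^{-2/9}\le\mathsf x\le Z^{2/45}$. If $\ex\lesssim Z^{5/3}$, then $\vt^6\lesssim Z^{-2/3}(\mathsf x^{-1}+\mathsf x^7)$, which is small for good $R$, and
\[
\sum_{R\text{ good}}R^3V(R)^2\vt^2\lesssim Z^{13/9},\qquad \sum_{R\text{ not good}}R^3V(R)^2\lesssim Z^{13/9}.
\]
The kernels $\mathsf k$ of the good radii add up to at most $|x-y|^{-1}$. So (ii) follows by summing Lemma~\ref{local}.

For (i) we also need a crude bound, in the manner of \cite{LSY}. Since $F^2\ge\sum f(x_i)^2$ and $(F-\bar F)^2\ge0$,
\begin{equation}\label{crude}
\cX\ge-C\min(1,\bar F)\av F .
\end{equation}
The right side integrates to at least $-C\int\kappa\rho_\gamma$, where
\[
\kappa(x)=\int_0^\infty\min\Big(1,\int_{B(x,2r)}\varrho\Big)\frac{dr}{r^2}\lesssim\min\big(Z,\ V(x)^{1/2}+|x|^{-1}\big).
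\]
By Lemma~\ref{count}, a dyadic shell in $Z^{-8/9}\le|x|\le Z^{-1/9}$ contributes $\lesssim R^3V(R)^2+\ex V(R)^{-1/2}$ to $\int\kappa\rho_\gamma$. The inner ball contributes $\lesssim Z^{7/6}+Z^{-8/9}\ex$, and the exterior contributes $\lesssim Z^{11/9}$. By \eqref{split} and the hypothesis, $\ex\lesssim Z^{5/3}+Z^{-2/9}\ex$. Hence $\ex\lesssim Z^{5/3}$.

We apply Lemma~\ref{local} for each good $R$, and \eqref{crude} to the remaining $(z,r)$. These are of three kinds.
\begin{itemize}
\item If $r\ge|z|/32$, only electrons with $|x|\le33r$ take part. The contribution is $\lesssim\int\min(Z,|x|^{-1})\rho_\gamma\lesssim Z^{4/3}$, again by Lemma~\ref{count}.
\item If $r<|z|/32$ and $z$ belongs to a radius that is not good, the contribution is bounded by $\int\kappa\rho_\gamma$ over the corresponding region. This is $O(Z^{13/9})$.
\item If $r<|z|/32$ and $R$ is good, then in rescaled units $r<r_0$ or $r>r_1$. These ranges contribute $\lesssim h^{-6}r_0^2+h^{-3}/r_1\lesssim h^{-4}\vt^2$.
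\end{itemize}
Summing over $R$ proves (i).
\end{proof}

\section{The classical orbits}\label{orb}

From here on lengths are measured in units of $Z^{-1}$ and energies in units of $Z^2$, and the auxiliary letters of Sections~\ref{red}--\ref{exch} are free again. Apart from spin, $H_1$ becomes the member $\eps=Z^{-2/3}$ of the family
\[
H=T-W,\qquad T=T_\delta(p),\qquad W(r)=\frac{u(\eps r)}r,\qquad u(r)=rw(r),\qquad 0\le\eps\le1 .
\]
For $\eps=0$, $W$ is the Coulomb potential. We put $t=\log r$, and a prime denotes $d/dt$. Let
\[
m=r^2W\asymp r(1+\eps r)^{-3},\qquad \omega=r^2m^{-1/2}\asymp r^{3/2}(1+\eps r)^{3/2},\qquad \sigma=-W'/W .
\]
Appendix~\ref{appA} shows the following. The function $\sigma$ increases with $\eps r$ from $1$ to $4$, and $\sigma'+(\sigma-2)^2\gtrsim1$. We have $-\partial_\eps W\asymp(1+\eps r)^{-4}$. Finally, $W$ and $\partial_\eps W$ extend holomorphically to a fixed strip $|\operatorname{Im}t|<c$, where $|W|$ keeps its size, $|\partial_\eps W|$ keeps its upper bound, and $|W-1/r|\lesssim\eps$.

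For $E\le0$ and $L>0$, with $|E|+\eps>0$, put
\[
v=W+E,\qquad q=2r^2v-L^2=2m(1-G),\qquad G=\frac{|E|}W+\frac{L^2}{2m}.
\]
We call $(E,L,\eps)$ \emph{admissible} if $q$ is positive somewhere, and assume this in the rest of the section. Since $(1/W)''=(\sigma^2+\sigma')/W$ and $(1/m)''=((\sigma-2)^2+\sigma')/m$, we have $G''\gtrsim G$. So $q$ has exactly two real zeros $t_-<t_+$. Let $r_\pm=e^{t_\pm}$. For a small constant $c_0$ and $\xi\ge1$ let
\[
\mathcal U_\xi=\{t:\ \dist(\operatorname{Re}t,[t_-,t_+])\le4c_0,\ |\operatorname{Im}t|\le4c_0/\xi\}.
\]
Nothing below changes if $4$ is replaced by $3$ here.

\begin{lemma}\label{fact}
On $\mathcal U_1$,
\begin{equation}\label{factor}
q=m\,\varphi(t)\,(1-e^{t_--t})(1-e^{t-t_+}),
\end{equation}
with $\varphi$ holomorphic, $|\varphi|\lesssim1$ and $\operatorname{Re}\varphi\gtrsim1$. For real $t$ with $\pm(t-t_\pm)\ge c_0/4$ we have $-q\gtrsim m(r_\pm)$.
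\end{lemma}

\begin{proof}
$G$ is bounded on a fixed complex neighbourhood of $[t_-,t_+]$. By the maximum principle, so is $\varphi$. Comparing $G$ with a hyperbolic cosine, by means of $G''\gtrsim G$, gives $1-G\gtrsim\min(1,t-t_-)\min(1,t_+-t)$ on $[t_-,t_+]$. So $\varphi\gtrsim1$ there, and Cauchy's estimate extends this to $\mathcal U_1$. For the last claim, \eqref{factor} and convexity give $G\ge1+c$. Hence $-q\gtrsim mG=|E|r^2+L^2/2$, and $m(r_-)\asymp L^2$ by \eqref{sizes} below.
\end{proof}

Define the action and the classical average by
\[
I=\frac1\pi\int_{t_-}^{t_+}q^{1/2}dt,\qquad I_E=\frac{\partial I}{\partial E}=\frac1\pi\int_{t_-}^{t_+}\frac{r^2\,dt}{q^{1/2}},\qquad
\bar f=\frac1{\pi I_E}\int_{t_-}^{t_+}\frac{f\,r^2\,dt}{q^{1/2}} .
\]
We measure the orbit by
\[
n=(2|E|+\eps)^{-1/2},\qquad X=1+\eps r_+,\qquad d=\min(1,t_+-t_-).
\]
At the maximum of $q$ one has $(2-\sigma)W=2|E|$. At that point, therefore, $\eps r\lesssim1$, $|E|\le W/2$ and $r\asymp n^2$. Also $r_+\le1/|E|$. Using these facts, the equations $q(t_\pm)=0$ and \eqref{factor}, we find
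\begin{equation}\label{sizes}
\begin{gathered}
L^2/2\le r_-\lesssim L^2,\qquad r_+\asymp n^2X,\qquad L^2\lesssim m(r_+)\asymp n^2/X^2,\\
X\asymp1+\min\big((\eps/|E|)^{1/4},(\eps L^2)^{-1/2}\big),\qquad I\asymp d^2n,\qquad n\asymp I+L,\\
I_E\asymp\omega(r_+)\asymp n^3X^3,\qquad -\partial_LI\asymp1,\qquad -\partial_\eps I\asymp n^3 .
\end{gathered}
\end{equation}
The symbol $\sum_\rho$ will denote a sum over the radii $\rho=2^jr_-$ in $[r_-,2r_+]$. We often use that $\sum_\rho m(\rho)^{-s}\lesssim L^{-2s}$ for $s>0$.

Integrals between the turning points are halves of contour integrals $\oint$ around $[t_-,t_+]$. On the contour at distance $c_0/\xi$, \eqref{factor} gives $|q|\gtrsim\theta|m|$ with $\theta=\xi^{-1}(d+\xi^{-1})$. So such an integral stays holomorphic, with the same bound, when $E$ and $L$ move in discs of radii
\begin{equation}\label{discs}
c\,\theta\,W(r_+)\qquad\text{and}\qquad c\,\theta L .
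\end{equation}
In terms of $I$, the first disc has radius $\asymp\theta\,m(r_+)^{1/2}\gtrsim\theta L$. All derivative bounds for such integrals below are Cauchy estimates in these discs. We take $\xi=1$ unless we say otherwise.

With $q_1=\delta^2r^2v^2$, the correction to the action is
\[
J=\frac1{2\pi}\oint\Big(\frac{q_1}{2q^{1/2}}-\frac{q'^2}{32\,q^{5/2}}\Big)dt .
\]
On the contour $|q_1|\lesssim1$, so direct estimation gives
\begin{equation}\label{Jb}
|J|\lesssim L^{-1},\qquad |J_E|\lesssim I_E/m(r_+),\qquad |\partial_\eps J|\lesssim n^3/L^2 .
\end{equation}
We fix a large constant $\ell_0$, and put $\cN=I+J$ for $\ell\ge\ell_0$ and $\cN=I$ for $\ell<\ell_0$. Then $\cN_E\asymp I_E$, and $\cN$ decreases with $\eps$.

We say that $f$ is \emph{controlled by} $(F,\xi)$ if $f$ is holomorphic on $\mathcal U_\xi$ and $|f|\le F(|r|)$ there. Here $F>0$ is non-increasing and $r^4F$ is non-decreasing. We then put
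\[
\Gamma(r)=m(r)^{-1/2}\int_{r_-/2}^{2r}F(s)\,\omega(s)\,\frac{ds}s .
\]
Since $F$ is non-increasing and $\omega$ grows geometrically,
\begin{equation}\label{Fb}
F+|\bar f|\lesssim W\Gamma\qquad\text{on the real points of }\mathcal U_1 .
\end{equation}

\begin{lemma}\label{g}
Let $f$ be controlled by $(F,\xi)$. The equation
\[
2qg'+q'g=r^2(f-\bar f)
\]
has a holomorphic solution on $\mathcal U_\xi$ with $|g|\lesssim\min(\xi,1/d)\,\Gamma$. Put
\[
f_1=\delta^2v(f-\bar f)-r^{-2}\big(\tfrac12g'''+2q_1g'+q_1'g\big).
\]
If $\xi=1$, then $|f_1|\lesssim\Gamma/r^2$ on a smaller rectangle. Under the variation $\dot v=f-\bar f$ one has $\dot I=0$ and $\dot J=I_E\overline{f_1}$.
\end{lemma}

\begin{proof}
Take $g=\frac12q^{-1/2}\int_{t_\pm}^tr^2(f-\bar f)q^{-1/2}dt$. The two base points give the same function, by the definition of $\bar f$, and $g$ is holomorphic at each of them. Use $t_+$ if $\operatorname{Re}t>t_+-d/2$ and $t_-$ otherwise, and integrate along a straight line. Then \eqref{factor} and \eqref{Fb} give $|g|\lesssim\Gamma/d$. If $d<1$, we also have $|f-\bar f|\lesssim\xi F|t-t_\mp|$ on the path, where $t_\mp$ is the other turning point. This gives $|g|\lesssim\xi\Gamma$. The bound on $f_1$ follows from Cauchy's estimate.

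The variation is $\dot q=4q^{1/2}(q^{1/2}g)'$ and $\dot q_1=2\delta^2r^2v(f-\bar f)$. Clearly $\dot I=0$. An integration by parts gives
\[
-\tfrac14\oint q_1q^{-3/2}\dot q=-\oint(2q_1g'+q_1'g)\,q^{-1/2}.
\]
With $z=q^{-1/4}$, the second part of $2\pi J$ is $-\frac12\oint z'^2$, and $\dot z=2z'g-zg'$. Its variation is
\[
\oint z''\dot z=-\tfrac12\oint g'(z^2)''=-\tfrac12\oint g'''q^{-1/2}.
\]
Adding the term with $\dot q_1$, we get $2\pi\dot J=\oint r^2f_1q^{-1/2}$.
\end{proof}

\section{Averages in an eigenfunction}\label{aver}

Let $\psi$ be a normalised eigenfunction of $H$, with angular momentum $\ell$, real radial part and eigenvalue $E<0$. Let $L=\ell+\frac12$, and write $\av\cdot$ for expectations in $\psi$. In this channel Hardy's inequality reads $p^2\ge L^2/r^2$.

\begin{lemma}\label{virial}
$\av{(1+r)^{-2}}\lesssim n^{-2}$.
\end{lemma}

\begin{proof}
The operator $H_s=T(sp)/s-W_{\eps/s}$, where the index on $W$ is the screening parameter, is unitarily equivalent to $H/s$. For $\delta>0$ the difference $H_s-H$ is bounded and differentiable in norm. The usual proof of the virial theorem therefore gives
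\[
\av{T/(1+\delta^2T)}+\av{\eps\partial_\eps W}=|E| .
\]
For $\delta=0$ this is the classical virial theorem. Finally, $T/(1+\delta^2T)\gtrsim\min(p^2,1)\gtrsim(1+r)^{-2}$ by Hardy's inequality.
\end{proof}

In the rest of this section $(E,L,\eps)$ is admissible. Let $\|\cdot\|_\rho$ be the $L^2$-norm on the shell $\rho/2\le r\le2\rho$, and put
\[
M(\rho)^2=\Big\langle\min\Big(\frac{1+r}\rho,\frac\rho{1+r}\Big)^{20}\Big\rangle .
\]
The next lemma is proved in Appendix~\ref{appB}.

\begin{lemma}\label{reg}
Let $\rho\ge1/100$.

{\rm(i)} For each fixed $j$, $\|\nabla^j\psi\|_\rho\lesssim\rho^{-j/2}M(\rho)$ and $\|T^j\psi\|_\rho\lesssim\rho^{-j}M(\rho)$.

{\rm(ii)} On the part of the shell where $\pm(t-t_\pm)\ge c_0$, the $L^2$-norm of $\psi$ is $\lesssim M(\rho)/m(r_\pm)$.
\end{lemma}

Let $\chi(t)$ be a smooth cut-off which equals $1$ within distance $c_0$ of $[t_-,t_+]$ and vanishes beyond distance $2c_0$. On its support $r\ge1/10$.

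\begin{lemma}\label{hyper}
If $f$ is controlled by $(F,\xi)$, then
\begin{equation}\label{h1}
|\av{\chi(f-\bar f)}|\lesssim\xi^3\min(\xi,1/d)\sum_\rho\Gamma\rho^{-2}M^2 .
\end{equation}
If $\xi=1$, then also
\begin{equation}\label{h2}
|\av{\chi(f-\bar f-f_1)}|\lesssim\sum_\rho\Gamma\rho^{-2}m^{-1/2}M^2 .
\end{equation}
\end{lemma}

\begin{proof}
Away from the origin $T\psi=v\psi$. Put $\phi=(1-\frac12\delta^2v)\psi=(1-\frac12\delta^2T)\psi$. By \eqref{kin},
\[
(p^2-2v-\delta^2v^2)\phi=\tfrac12\delta^4(v^3-T^3)\psi .
\]
For the radial parts, and with $y=r^{1/2}\phi$, this reads
\[
-y''-(q+q_1)y=\tfrac12\delta^4r^{5/2}(v^3-T^3)\psi .
\]
Let $G_0=\chi g$, with $g$ from Lemma~\ref{g}. Multiply the equation by $2G_0y'-G_0'y$ and integrate in $t$. The left side becomes
\[
\int\big\{2(q+q_1)G_0'+(q+q_1)'G_0+\tfrac12G_0'''\big\}y^2\,dt ,
\]
and $r^2y^2dt$ is the radial measure of $|\phi|^2$.

First let $\xi=1$. By Lemma~\ref{reg}(i), the right side is $\lesssim\sum_\rho\Gamma\rho^{-3}\rho^{1/2}M^2$, and $\rho^{-1/2}\le m^{-1/2}$. By Lemma~\ref{reg}(ii), the terms with derivatives of $\chi$ are $\lesssim\sum_\rho\Gamma\rho^{-2}m^{-1}M^2$. In the remaining terms insert $|\phi|^2=(1-\delta^2v+O(W^2))|\psi|^2$. By \eqref{Fb} and $W\le1/m$, they equal $\av{\chi(f-\bar f-f_1)}$ up to an error of the same size. This is \eqref{h2}.

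For general $\xi$ the same terms occur, with $|g^{(j)}|\lesssim\xi^j\min(\xi,1/d)\Gamma$. Treating $f_1$ as an error too gives \eqref{h1}.
\end{proof}

For large $\ell$ the eigenfunction is dominated by the classical distribution. Let $\hat\omega=\omega$ on $[r_-,r_+]$, and $\hat\omega(\rho)=\omega(r_\pm)(\rho/r_\pm)^{\mp10}$ beyond $r_\pm$.

\begin{lemma}\label{env}
For $\ell\ge\ell_0$ and $\rho\ge1$,
\[
M(\rho)^2\lesssim\hat\omega(\rho)/I_E,\qquad \av{r^{-1}1(r<2)}\lesssim M(1)^2/L .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be a radial cut-off which equals $1$ for $r\le2$ and $0$ for $r\ge4$. Then $(\eta\psi,(H-E)\eta\psi)=\av{\mathsf L_\eta}\lesssim M(1)^2$. In our channel $T\ge|p|-1\ge L/r-1$, by operator monotonicity of the square root. This gives the second claim.

For small $\kappa>0$ let $B=\sup_{\rho\ge1}M(\rho)^2/(\hat\omega(\rho)+\kappa)$, which is finite. Given $\rho_1\in[r_-,r_+]$, apply \eqref{h1} to $f=(1+r/\rho_1)^{-4}$. Here $\bar f\lesssim\omega(\rho_1)/I_E$ and $\Gamma\lesssim m^{-1/2}\omega(\rho_1)$. Hence
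\[
\av{\chi f}\lesssim\omega(\rho_1)\Big(I_E^{-1}+B\sum_\rho m^{-1}+B\kappa\Big)\lesssim\omega(\rho_1)\big(I_E^{-1}+BL^{-2}+B\kappa\big).
\]
This bounds the mass of $\psi$ in each shell within $\{\chi=1\}$. Outside $\{\chi=1\}$, the mass in a shell of radius $\rho\ge1$, or in the ball $r<2$ with $\rho=1$, is $\lesssim M(\rho)^2/L$. This follows from Lemma~\ref{reg}(ii) and the second claim. Now sum these masses against the weight in $M$, which decays faster than $\hat\omega$ varies. We obtain $B\lesssim I_E^{-1}+B(L^{-1}+\kappa)$. Take $\ell_0$ large and let $\kappa\to0$.
\end{proof}

Let $\ell\ge\ell_0$. Suppose that $f$ agrees on $\{\chi=1\}$ with a function controlled by $(F,\xi)$, and that $|f|\le F$ for $r\ge1$ and $|f|\le F(1)/r$ for $r<1$. By \eqref{Fb} and Lemmas~\ref{reg}(ii) and~\ref{env}, the region where $\chi\ne1$ contributes $\lesssim I_E^{-1}\sum_\rho\Gamma m^{-3/2}$ to $\av{|f|+|\bar f|}$. So Lemma~\ref{hyper} gives
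\begin{align}
I_E\,|\av f-\bar f|&\lesssim\xi^3\min(\xi,1/d)\sum_\rho\Gamma m^{-1/2},\label{a1}\\
I_E\,|\av f-\bar f-\av{\chi f_1}|&\lesssim\sum_\rho\Gamma m^{-1}\qquad(\xi=1).\label{a2}
\end{align}

\section{The eigenvalues}\label{eig}

Let $E_k(\eps)$, $k\ge0$, be the min-max values of $H$ in the channel $\ell$, counted without the multiplicity $2\ell+1$. Thus $E_k(\eps)=0$ if there are at most $k$ negative eigenvalues. These functions are non-decreasing and Lipschitz in $\eps$. At almost every $\eps$ with $E_k(\eps)<0$, the derivative is $-\av{\partial_\eps W}$ in some eigenfunction. We begin with the starting point of the deformation.

\begin{lemma}\label{start}
{\rm(i)} For $\eps>0$ each channel has $O(\eps^{-1/2})$ negative eigenvalues.

{\rm(ii)} For $\eps=0$ and $\ell<\ell_0$, $(2|E_k|)^{-1/2}=k+O(1)$, and $|E_k|\asymp(k+1)^{-2}$.

{\rm(iii)} For $\eps=0$ and $\ell\ge\ell_0$, $E_k$ is admissible and $\cN(E_k)=k+\frac12+O(L^{-3})$.
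\end{lemma}

\begin{proof}
Apply \eqref{ims} at a large fixed radius $\rho_0$. By \eqref{dly}, the inner operator, including its share of the localisation error, has $O(1)$ negative eigenvalues. The outer operator is bounded below by $T-\tilde W$, where $0\le\tilde W\le\min(1,W+Ce^{-r/2})$. For $U=\tilde W+E$ we have pointwise
\[
2\delta^{-2}|\psi-\phi|^2-U|\psi|^2\ge-\frac{U}{1-\delta^2U/2}\,|\phi|^2\ge-(U+U^2)|\phi|^2 .
\]
By \eqref{pade}, the number of eigenvalues below $E$ in any channel is therefore at most $C$ plus the number of negative eigenvalues of
\[
-\tfrac12\partial_r^2-\tilde W-\tilde W^2-E-E^2
\]
on the half-line, with a Dirichlet condition.

For $E=0$ the potential is at most $C\min(1,W)$, which is non-increasing. Calogero's bound \cite[Theorem XIII.9]{RS} then gives at most $C\int\min(1,W)^{1/2}dr$ eigenvalues. This proves (i).

For $\eps=0$ we have $\tilde W+\tilde W^2\le1/(r-C)$ for $r>C$. A Dirichlet condition at $r=C$ changes the count by at most one. So for $|E|\le\frac12$ there are at most $(2|E|)^{-1/2}+O(1)$ eigenvalues below $E$. The opposite bound follows from $T\le p^2/2$, and $H\ge-C$ by \eqref{crit}. This proves (ii).

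For (iii) we vary $\delta$. For the Coulomb potential $I=n-L$, $I_E=n^3$, $\overline{r^{-1}}=n^{-2}$ and $\overline{r^{-2}}=n^{-3}L^{-1}$. The second part of $J$ equals $-\frac1{24\pi}\partial_{L^2}\int q''q^{-1/2}dt$, and this vanishes because the integral is $-2\pi n$. Hence
\[
J=\tfrac12\delta^2n^3\,\overline{v^2}=\delta^2\Big(\frac1{2L}-\frac3{8n}\Big).
\]
The gradient of a function in the channel $\ell$ lies in the channels $\ell\pm1$. So Hardy's inequality gives
\[
\|\nabla(\psi/r)\|\lesssim L^{-1}\|p^2\psi\|,\qquad \|r^{-2}\psi\|\lesssim L^{-2}\|p^2\psi\| .
\]
For large $\ell$ a Neumann series then shows that the eigenfunctions are in $H^2$. Moreover
\[
\||p|T\psi\|\le\||p|(T-E)\psi\|\lesssim L^{-1}\|p^2\psi\|\lesssim L^{-1}\big(\|T\psi\|+\||p|T\psi\|\big).
\]
As $\|T\psi\|^2=\av{v^2}$, it follows that
\[
\av{p^4}\lesssim\av{v^2},\qquad \av{T^3}\lesssim L^{-2}\av{v^2},\qquad \av{v^21(r<1)}\lesssim L^{-4}\av{v^2}.
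\]
In particular $\av{p^4}\lesssim1$, so by min-max $E_k$ is continuous at $\delta=0$. There $I=k+\frac12$.

As long as $E_k$ is admissible, apply \eqref{a1} to $v^21(r\ge1)$, with $F=C(r^{-2}+E^2)$ and $\Gamma\lesssim m^{-1/2}/L$. This gives $n^3\av{v^2}=n^3\overline{v^2}+O(L^{-3})$. By \eqref{kin} and the Feynman-Hellmann theorem,
\[
\frac{dn}{d(\delta^2)}=-\frac{n^3}2\Big\langle\frac{T^2}{1+\delta^2T}\Big\rangle=-\frac1{2L}+\frac3{8n}+O(L^{-3}).
\]
So $I$ stays above $\frac14$, and $I+J$ changes by $O(L^{-3})$.
\end{proof}

For $\ell<\ell_0$ we consider only $k\ge k_0$, with $k_0$ a large constant. These eigenvalues are admissible for small $\eps$, as long as they are negative. Since $0\le E_k(\eps)-E_k(0)\lesssim\eps$, we have in all cases
\begin{equation}\label{nk}
n\asymp\min(k+L,\eps^{-1/2}).
\end{equation}

\begin{lemma}\label{adia}
Let $\nu(\eps)=\cN(E_k(\eps),L,\eps)$. While $E_k(\eps)$ is negative and admissible,
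\[
\Big|\frac{d\nu}{d\eps}\Big|\lesssim X^3\log(2+n)\quad(\ell\ge\ell_0),\qquad
\Big|\frac{d\nu}{d\eps}\Big|\lesssim\frac{I_E}n\quad(\ell<\ell_0).
\]
\end{lemma}

\begin{proof}
Let $f=\partial_\eps W$. It is controlled by $(F,1)$ with $F=C(1+\eps r)^{-4}$, and then $\Gamma\lesssim r$. Along the deformation, $dv/d\eps=(f-\bar f)-(\av f-\bar f)$. For $\ell\ge\ell_0$, Lemma~\ref{g} gives
\[
\frac{d\nu}{d\eps}=I_E\overline{f_1}-(I_E+J_E)(\av f-\bar f).
\]
The function $f_1$ is controlled by $(C/r,1)$, with a corresponding $\Gamma$ of size $(1+\eps r)^3$. Apply \eqref{a2} to $f$ and \eqref{a1} to $\chi f_1$. We obtain
\[
I_E\,|\av f-\bar f-\overline{f_1}|\lesssim\sum_\rho(1+\eps\rho)^3\lesssim X^3\log(2+n).
\]
Also $|\overline{f_1}|\lesssim1/r_+$. By \eqref{Jb} and \eqref{sizes}, $|J_E\overline{f_1}|\lesssim X^4/n\lesssim X^3$. This proves the first bound.

For $\ell<\ell_0$ we have $d\nu/d\eps=-I_E(\av f-\bar f)$. By \eqref{h1} and Lemma~\ref{virial},
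\[
|\av{\chi(f-\bar f)}|\lesssim\av{(1+r)^{-1}}\lesssim1/n .
\]
The region inside $r_-\lesssim1$ contributes $O(n^{-2})$, by the same lemma. Outside $r_+$ we have $|f|+|\bar f|\lesssim X^{-3}$, and by Lemma~\ref{reg}(ii) the mass there, where $\chi\ne1$, is $\lesssim1/m(r_+)\asymp X^2/n^2$.
\end{proof}

From now on $h=Z^{-1/3}$, and all quantities are taken at $\eps=h^2$ unless we say otherwise. Let $L_{\max}=\max\sqrt{2m}\asymp1/h$. For $L<L_{\max}$ let $\cE(\nu)$ be the inverse function of $E\mapsto\cN$, extended by $0$ for $\nu\ge\nu_*:=\cN(0)$. Let $\nu_k=\nu(0)$ be the value of $\cN$ at the Coulomb eigenvalue. By Lemma~\ref{start}, $\nu_k=k+\frac12+O(L^{-3})$ for all $\ell$.

\begin{prop}\label{BS}
{\rm(i)} The channels with $L\ge L_{\max}$ have no negative eigenvalues.

{\rm(ii)} Let $L<L_{\max}$. For $k\ge C/h$ both $E_k$ and $\cE(\nu_k)$ vanish. For smaller $k$,
\[
|E_k-\cE(\nu_k)|\lessapprox h^2(k+L)^{-3}\quad(\ell\ge\ell_0),\qquad
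|E_k-\cE(\nu_k)|\lesssim h^2(k+L)^{-1}\quad(\ell<\ell_0).
\]

{\rm(iii)} Let $\ell\ge\ell_0$, $L<L_{\max}$ and $\theta_L=C(L^{-1}+h^{-1}L^{-3}\log Z)$. If $E_k<0$, then $|I(E_k)-k-\frac12|\le\theta_L$. If $E_k=0$, then $I(0)\le k+\frac12+\theta_L$.
\end{prop}

\begin{proof}
Let $\ell\ge\ell_0$. While $I\le1$ we have $n\asymp L$, $X\asymp1$ and $\eps\lesssim L^{-2}$. So $\nu$ changes by $O(L^{-2}\log L)$ in total during such times. As $|\nu-I|\lesssim1/L$, the action never drops below $\frac14$. Thus $E_k(\eps)$ is admissible for as long as it is negative, which proves (i).

The first claim in (ii) follows from Lemma~\ref{start}(i) and $\nu_*\lesssim1/h$. For the second, consider $\cE(\nu(\eps))$ for $0\le\eps\le h^2$. It starts at $\cE(\nu_k)$. It ends at $E_k$: if the eigenvalue reaches $0$ earlier, then at that moment $\nu\ge\nu_*$, since $\cN$ decreases with $\eps$. The function is constant where $\nu(\eps)>\nu_*$.

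Where $\nu(\eps)<\nu_*$, compare the orbit $(E_k(\eps),L,\eps)$ with the orbit $(\cE(\nu(\eps)),L,h^2)$. Both have $n\asymp\nu+L\lesssim1/h$, and $\cE(\nu(\eps))\ge E_k(\eps)$ by monotonicity. If the first orbit has $X\ge2$, then $\eps\asymp n^{-2}\asymp h^2$. The formula for $X$ in \eqref{sizes} therefore shows that $X$ for the first orbit is at most a constant times $X$ for the second. The same then holds for $I_E$. By Lemma~\ref{adia} and \eqref{nk}, the derivative of $\cE(\nu(\eps))$ is $\lessapprox(k+L)^{-3}$ for $\ell\ge\ell_0$, and $\lesssim(k+L)^{-1}$ for $\ell<\ell_0$. This proves (ii).

For (iii) we may assume $k\lesssim1/h$. For $\eps\le ch^2$ we then have $|E_k(\eps)|\gtrsim h^2$, and so $X\lesssim1$. For larger $\eps$, $X\lesssim(hL)^{-1}$. Integrate Lemma~\ref{adia} and use $|J|\lesssim1/L$.
\end{proof}

\section{The sum of the eigenvalues}\label{sum}

We prove Proposition~\ref{P2}. A superscript $C$ marks quantities for the Coulomb potential. Let $L_*$ be the largest integer with $I(0,L_*)\ge1$, so that $L_{\max}-L_*\lesssim1$. The $O(1)$ channels with $L_*<L<L_{\max}$ have $O(1)$ eigenvalues each, all of size $O(h^3)$. They contribute $O(h^2)$ to $\Sigma/Z^2$ and to $\Psi/Z^2$. So let $L<L_*$.

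\subsection*{The sum over $k$}
Let $E_{\min}$ be the energy of the circular orbit. By \eqref{discs}, $\cE$ extends holomorphically to $\nu=0$. For $\nu<\nu_*$ and $j\le4$ we have
\[
|\partial_\nu^j\cE|\lesssim W(r_+)\,m(r_+)^{-j/2}\lesssim(\nu+L)^{-2-j}.
\]
We claim that $\cD=\cE-\cE^C$ satisfies
\begin{equation}\label{Db}
|\partial_\nu^j\cD|\lesssim h^2(\nu+L)^{-j}\qquad(j\le3,\ \nu\ne\nu_*).
\end{equation}
For $\nu+L\ge c/h$ this holds for $\cE$ and $\cE^C$ separately. For $\nu+L<c/h$, replace $W$ by $1/r+z(W-1/r)$ on the contour of the Coulomb orbit. All our integrals are holomorphic, with unchanged bounds, for $|z|\le c(hn)^{-2}$. By Schwarz's lemma, the difference between $z=1$ and $z=0$ gains a factor $(hn)^2$. This proves \eqref{Db}. In particular, the total variation of $\cD$ is $O^*(h^2)$.

Let $\ell\ge\ell_0$. Since $E_k(0)=\cE^C(\nu_k)$, Proposition~\ref{BS} gives
\[
\sum_k\big(E_k-E_k(0)\big)=\sum_k\cD(k+\tfrac12)+O^*(h^2L^{-2}).
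\]
Now $\mu(\nu)$ is the periodic Bernoulli function $B_2(\nu+\frac12)$, and $\partial_\nu\cD$ jumps only at $\nu_*$, by $-1/\cN_E(0)$. The Euler-Maclaurin formula and \eqref{Db} yield
\[
\sum_k\cD(k+\tfrac12)=\int_0^\infty\cD\,d\nu+\frac1{24}\partial_\nu\cD(0)+\frac{\mu(\nu_*)}{2\cN_E(0)}+O(h^2L^{-2}).
\]
By \eqref{Jb}, replacing $\cN$ by $I$ in the third term costs $O(h^3/L)$. Next,
\[
\int_0^\infty\cE\,d\nu+\frac1{24}\partial_\nu\cE(0)=\Phi(L)+O(L^{-5}),\qquad
\Phi(L):=-\int_{E_{\min}}^0(I+J)\,dE+\frac1{24I_E(E_{\min})},
\]
because $\cN(E_{\min})=O(1/L)$. The remainder here involves only orbits near the circular one. By the same use of Schwarz's lemma, it differs from its Coulomb value by $O(h^2L^{-3})$. Altogether,
\begin{equation}\label{chan}
\sum_kE_k=\Phi(L)+c_\ell+\frac{\mu(I(0))}{2I_E(0)}+O^*\big(h^2L^{-2}+h^3L^{-1}\big),
\end{equation}
where $c_\ell=\sum_kE_k(0)-\Phi^C(L)$ does not depend on $h$. The Euler-Maclaurin formula for $\cE^C$ shows that $c_\ell=O(L^{-4})$.

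For $\ell<\ell_0$, the terms $k<k_0$ change by $O(h^2)$. Proposition~\ref{BS}(ii) and \eqref{Db} then give $\sum_k(E_k-E_k(0))=\int\cD\,d\nu+O^*(h^2)$. In view of \eqref{Phib} below, \eqref{chan} holds for these channels as well.

\subsection*{The function $\Phi$}
The second part of $J$ is $-\frac1{24\pi}\partial_{L^2}Y$, with $Y=\int q''q^{-1/2}dt$. At the circular orbit, $Y\,\partial_{L^2}E_{\min}=-\pi/I_E$. So this part of $J$ and the last term of $\Phi$ together contribute $\frac1{24\pi}\partial_{L^2}\int_{E_{\min}}^0Y\,dE$. All integrals over $E$ are now elementary, since $dE=dq/2r^2$ at fixed $t$, and $q''-4q$ does not depend on $E$.

From here on let $q=A^2-L^2$, with $A^2=2m$, and integrate over $\{q>0\}$. Using $\int q'q^{-1/2}r^{-2}dt=4\int q^{1/2}r^{-2}dt$, we find $\Phi=\Phi_0+\Phi_1$, where
\begin{align*}
\Phi_0&=-\frac1{3\pi}\int q^{3/2}\,\frac{dt}{r^2},\\
\Phi_1&=-\frac1{48\pi}\int\Big(\frac{q''-q'}{q^{1/2}}-4q^{1/2}\Big)\frac{dt}{r^2}-\frac{\delta^2}{16\pi}\int\!\!\int_0^q\frac{(s+L^2)^2}{s^{1/2}}\,ds\,\frac{dt}{r^4}.
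\end{align*}
In the Coulomb case $q''=q'$, $\Phi_0^C=-1/2L$, and $\Phi_1^C$ is a constant times $L^{-3}$. For $0<L<L_{\max}$ and $j\le2$,
\begin{equation}\label{Phib}
|\partial_L^{j+1}(\Phi_0-\Phi_0^C)|\lesssim h^2L^{-j},\qquad |\partial_L^j(\Phi_1-\Phi_1^C)|\lesssim h^2L^{-1-j}.
\end{equation}
To see this, write $\partial_L\Phi_0/L$ and $\Phi_1$ as contour integrals. For $|r|\le c/h^2$ we may use the same contour for both potentials. The integrands are then $O(|r|^{-3/2})$, and they differ by $O(h^2|r|^{-1/2})$. The remaining parts of the contours contribute $O(h^3)$. This gives $j=0$, and Cauchy's estimate gives the rest.

\subsection*{The sum over $\ell$}
We multiply \eqref{chan} by $2L$ and sum over $L<L_*$. The errors add up to $O^*(h^2)$, and $\sum2Lc_\ell$ is a constant up to $O(h^2)$. The oscillating terms give $\Psi/2Z^2+O(h^2)$.

By \eqref{Phib}, the function $2L\Phi_0$ has second derivative $O(h^2)$ and third derivative $O(h^2/L)$. It vanishes at $L_{\max}$, together with its first derivative. At $L=0$ its derivative is $2\lim(\Phi_0-\Phi_0^C)$. With $A_C^2=2r$, the Euler-Maclaurin formula gives
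\[
\sum2L\Phi_0=-\frac2{15\pi}\int A^5\,\frac{dt}{r^2}-\frac1{36\pi}\int(A^3-A_C^3)\frac{dt}{r^2}+O^*(h^2).
\]
Put $\Phi_1=0$ for $L>L_{\max}$. By \eqref{Phib} again, $\sum2L\Phi_1$ equals a constant plus
\begin{multline*}
\int_0^\infty2L(\Phi_1-\Phi_1^C)\,dL=-\frac1{24\pi}\int\Big\{\big((A^2)''-(A^2)'\big)A-\frac43(A^3-A_C^3)\Big\}\frac{dt}{r^2}\\
+\frac{\delta^2}{28\pi}\int(A_C^7-A^7)\frac{dt}{r^4},
\end{multline*}
up to $O^*(h^2)$. Differentiation shows that
\[
r^{-2}\Big\{\big((A^2)''-(A^2)'\big)A-\frac23(A^3-A_C^3)\Big\}=2r^2A\,\Delta W+\frac43\big(r^{-2}(A^3-A_C^3)\big)' .
\]
The last term integrates to zero, and $\Delta W=\frac4{3\pi Z}(2W)^{3/2}$. Including the factor $2$ for spin, we arrive at
\begin{multline*}
\frac\Sigma{Z^2}=-\frac1{15\pi^2}\int_{\R^3}(2W)^{5/2}+s(\delta)-\frac2{9\pi^3Z}\int_{\R^3}W^2\\
+\frac{\delta^2}{56\pi^2}\int_{\R^3}\big\{(2/r)^{7/2}-(2W)^{7/2}\big\}+\frac\Psi{Z^2}+O^*(h^2).
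\end{multline*}
In atomic units this is Proposition~\ref{P2}.\qed

\section{The density and the trial state}\label{dens}

We need two further known results. Fefferman and Seco \cite{FS2} proved that the function $\Omega\mapsto\int(2w-\Omega^2/r^2)_+^{1/2}dr$ has second derivative at most $-c<0$ on the interval of $\Omega>0$ where it is positive. With $I_*(L)=I(0,L)$, this means that
\begin{equation}\label{aper}
\partial_L^2I_*\le-ch .
\end{equation}
Van der Corput's theorem \cite[Chapter 2]{Kr} states that, if $\phi\in C^2[a,b]$ and $|\phi''|\ge\lambda_2$ with $0<\lambda_2\le1$, then
\begin{equation}\label{vdc}
\Big|\sum_{a\le j\le b}\big(\phi(j)-\lfloor\phi(j)\rfloor-\tfrac12\big)\Big|\lesssim|\phi'(b)-\phi'(a)|\,\lambda_2^{-2/3}+\lambda_2^{-1/2}.
\end{equation}

Let $N_\ell$ be the number of negative eigenvalues in the channel $\ell$. Choose $\Lambda=h^{-1/3}(\log Z)^C$ so that $\theta_L\le1/10$ for $L\ge\Lambda$. By Proposition~\ref{BS}(iii), $N_\ell$ lies between the numbers $\lfloor I_*+\frac12\pm2\theta_L\rfloor$. Apply \eqref{vdc} on dyadic ranges of $L$, with $\theta_L$ replaced by its maximum on each range. For every interval $\mathcal J\subset[\Lambda,L_{\max})$ we get
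\begin{equation}\label{latt}
\Big|\sum_{L\in\mathcal J}(N_\ell-I_*)\Big|\lessapprox h^{-2/3}\operatorname*{osc}_{\mathcal J}\partial_LI_*+h^{-1/2}.
\end{equation}
Here $\partial_LI_*$ is bounded and monotone. We also note the elementary estimate
\begin{equation}\label{elem}
\sum_\ell2L(A^2-L^2)_+^{1/2}=\tfrac23A^3+O(A^{3/2})\qquad(A>0).
\end{equation}

Let $\gamma_0$ be the projection onto all negative eigenvalues of $H_1$. In the present units $\varrho=(2W)^{3/2}/3\pi^2$. Put $\tilde\rho=\rho_{\gamma_0}-\varrho$, which is radial, and
\[
\mathcal M(s)=\int r^{-1/2+is}\,\tilde\rho\,dx .
\]
By Newton's theorem and the Fourier transform of $e^{-|t|/2}$, the Coulomb energy in atomic units is
\begin{equation}\label{mellin}
D(\tilde\rho)=\frac Z{4\pi}\int_\R\frac{|\mathcal M(s)|^2}{s^2+1/4}\,ds\lesssim Z\Big(\int r^{-1/2}|\tilde\rho|\,dx\Big)^2 .
\end{equation}

\subsection*{Small angular momenta}
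For $\ell\ge\ell_0$, Lemma~\ref{env} gives $\av{r^{-1/2}}\lesssim1/n$. For $\ell<\ell_0$ we have $\av{r^{-3/4}}\lesssim1$, by \eqref{crit} and $T\ge\frac\pi2|p|-C$. Lemma~\ref{virial} and H\"older's inequality then give $\av{r^{-1/2}}\lesssim n^{-1/2}$. As $k\lesssim1/h$ and $n\asymp k+L$,
\begin{equation}\label{low}
\sum_{L\le\Lambda}2L\sum_k\av{r^{-1/2}}\lessapprox h^{-2/3}.
\end{equation}

\subsection*{Low frequencies}
Let $f=r^{-1/2+is}$ and $\xi=1+|s|$. We claim that
\begin{equation}\label{Mlow}
|\mathcal M(s)|\lessapprox h^{-2/3}+\xi h^{-1/2}+\xi^3 .
\end{equation}
Let $L>\Lambda$. The function $f$ is controlled by $(Cr^{-1/2},\xi)$, with $\Gamma\lesssim r^{1/2}(1+\eps r)^3$. By \eqref{a1} and $X\lesssim n/L$,
\[
|\av f-\bar f|\lessapprox\xi^3d^{-1}n^{-3}X^{3/2}\lesssim\xi^3d^{-1}(nL)^{-3/2}.
\]
Since $d^2\asymp(k+\frac12)/n$, the sum of this over $k$ is $\lessapprox\xi^3L^{-2}$.

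Write $\bar f=a(\nu)$ as a function of the action $\nu=I\in[0,I_*]$, and extend $a$ linearly beyond $I_*$. By \eqref{discs}, now with the contour at distance $c_0/\xi$,
\[
|\partial_\nu^ja|\lesssim n^{-1}\Big(\frac{\xi}{L(d+1/\xi)}\Big)^j,\qquad d^2\asymp\nu/n .
\]
Replacing $I(E_k)$ by $k+\frac12$ in $\sum_ka(I(E_k))$ thus costs $O^*(\xi\theta_L/L)$. The midpoint rule has an error of at most $C\int|\partial_\nu^2a|\,d\nu\lessapprox\xi^2L^{-2}$, for $\xi\le Z$. We use only this range; beyond it \eqref{Mlow} is trivial. Moreover $\int_0^{I_*}a\,d\nu=\pi^{-1}\int fq_+^{1/2}dt$, with $q$ taken at $E=0$. Therefore
\[
\sum_k\av f=\frac1\pi\int fq_+^{1/2}dt+(N_\ell-I_*)\,a(I_*)+O^*\big(\xi^3L^{-2}+\xi\theta_L/L\big).
\]
Multiply by $2L$ and sum over $L>\Lambda$. The errors give $O^*(\xi^3+\xi h^{-1/3})$.

The weight $b(L)=2La(I_*)$ is bounded. By \eqref{discs}, $|\partial_Lb|\lesssim h\xi/d$, where $d^2\asymp h(L_{\max}-L)$. So $b$ has total variation $O(\xi)$. Divide the range of $L$ into $O(\xi)$ intervals on each of which the variation is at most $1$. Summation by parts and \eqref{latt} give
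\[
\Big|\sum_{L>\Lambda}b(L)(N_\ell-I_*)\Big|\lessapprox h^{-2/3}+\xi h^{-1/2}.
\]
In the main term the channels $L\le\Lambda$ may be included, at a cost $O^*(\Lambda^2)$. By \eqref{elem}, its sum over all $\ell$ is $\frac12\int f\varrho$, up to $C\int r^{-1/2}m^{3/4}dt\lesssim h^{-1/2}$. Together with \eqref{low}, this proves \eqref{Mlow}.

\subsection*{High frequencies}
Let $\mathcal O$ be the region where $r<h^{-2/3}$ or $r>h^{-8/3}$. For $L>\Lambda$ we have $r_-\ge L^2/2$ and $r_+\lesssim h^{-3}/L$. So Lemma~\ref{env} gives
\[
\av{r^{-1/2}1_{\mathcal O}}\lesssim(L^2n^{-3}+h^{4/3})(h^{-1/3}/L)^{10}.
\]
Summing this, and using \eqref{low} and the size of $\varrho$, we get $\int_{\mathcal O}r^{-1/2}|\tilde\rho|\lessapprox h^{-2/3}$.

The complement of $\mathcal O$ is covered by dyadic shells to which Lemma~\ref{ph} applies, since $\Tr\gamma_0\lesssim Z$ and $\ex(\gamma_0)=0$. On the shell of radius $\rho$ the local semi-classical parameter is $m(\rho)^{-1/2}$. There $\int r^2s_1^2\lessapprox m^2/\rho\lesssim h^{-2}$ and $\int r^{-1/2}s_2\lessapprox1$. Thus $\tilde\rho=\tilde\rho_1+\tilde\rho_2$ with
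\[
\int r^2\tilde\rho_1^2\,dx\lessapprox h^{-2},\qquad \int r^{-1/2}|\tilde\rho_2|\,dx\lessapprox h^{-2/3}.
\]
Apply Plancherel's theorem in $t$ to $\tilde\rho_1$. For $K\ge1$ it follows that
\[
\int_{|s|>K}|\mathcal M(s)|^2s^{-2}ds\lessapprox h^{-2}K^{-2}+h^{-4/3}.
\]
Insert this and \eqref{Mlow} into \eqref{mellin}, and take $K=Z^{2/21}$. The result is
\begin{equation}\label{Dfin}
D(\tilde\rho)\lessapprox Z\big(h^{-4/3}+Kh^{-1}+K^5+h^{-2}K^{-2}\big)\lesssim Z^{31/21}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P3}]
We have $\Tr\gamma_0=2\sum2LN_\ell$. By \eqref{elem}, $2\sum2LI_*=Z+O(h^{-3/2})$. The channels $L\le\Lambda$ contribute $O(\Lambda^2/h)$ to both sums. Hence \eqref{latt} gives $|\Tr\gamma_0-Z|\lessapprox h^{-5/3}$.

Let $\Lambda_1=h^{-5/6}(\log Z)^C$. Remove from $\gamma_0$ the highest level in every channel with $\Lambda_1\le L\le2\Lambda_1$, and call the result $\gamma$. This removes $\asymp\Lambda_1^2$ states, so $\Tr\gamma\le Z$ if $C$ is large. Each removed level has $I_*-I(E_k)\le2$. It therefore lies in the disc \eqref{discs} around $E=0$, where $I_E\asymp h^{-3}(hL)^{-3}$. So $|E_k|\lesssim h^6L^3$, and in atomic units
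\[
\ex(\gamma)\lesssim Z^2h^6\Lambda_1^5\lessapprox Z^{25/18}\le Z^{13/9}.
\]
The removed states have $\av{r^{-1/2}}\lesssim h$. By the inequality in \eqref{mellin}, their total density has Coulomb energy $\lesssim Z(h\Lambda_1^2)^2\lessapprox Z^{13/9}$. Since $D^{1/2}$ is a norm, \eqref{Dfin} completes the proof.
\end{proof}

This also ends the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{sharp}]
Let $\Psi_Q$ be the sum \eqref{Psi} over $\ell\ge1$, with $\ell(\ell+1)$ in place of $L^2$. Up to constant rescalings of $Z$ and of the energy, this is the sum studied in \cite{CFS}. It is shown there that $\Psi_Q=O(Z^{3/2})$, and that it is not $o(Z^{3/2})$.

In atomic units $1/\tau_\ell\lesssim Z$. Passing from $L^2$ to $\ell(\ell+1)$ changes $I_\ell$ by $O(1/L)$, and $\tau_\ell$ by a factor $1+O(L^{-2})$. At most $O(1)$ terms appear or disappear. Hence $\Psi-\Psi_Q=O(Z^{4/3})$. In the same way, rounding $Z$ to an integer changes $\Psi$ by $O(Z^{4/3})$. The corollary now follows from Theorem~\ref{main}.
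\end{proof}

\appendix

\section{The Thomas-Fermi potential}\label{appA}

We prove the facts quoted at the beginning of Section~\ref{orb}. It is classical \cite{LS,Li} that $u=rw$ is positive, convex and decreasing, with $u(0)=1$ and a finite slope at $0$. Also, $r^4w$ is non-decreasing, which expresses that $V$ increases with $Z$, and it has a finite limit.

Hence $\sigma=-w'/w$ lies in $[1,4]$, and $\kappa=r^2\Delta w/w$, a constant times $r^2w^{1/2}$, is positive and bounded. The Thomas-Fermi equation becomes
\[
\sigma'=\sigma^2-\sigma-\kappa,\qquad \kappa'=\kappa\,(2-\sigma/2)\ge0 .
\]
In particular $\sigma''=(2\sigma-1)\sigma'-\kappa'$. If $\sigma'$ were negative at some point, then $\sigma''\le\sigma'<0$ from there on, which contradicts $\sigma\ge1$. If $\sigma'$ vanished at some point, then $\sigma''$ and $\kappa'$ would vanish there too. The solution would be constant, which contradicts $\kappa\to0$ as $t\to-\infty$. So $\sigma'>0$, and the limits of $\sigma$ are $1$ and $4$. This gives $\sigma'+(\sigma-2)^2\gtrsim1$, and $-\partial_ru=(\sigma-1)w\asymp(1+r)^{-4}$.

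A bounded solution of a polynomial system extends to a bounded holomorphic function on a strip around the real axis. As $(\log w)'=-\sigma$, the same strip carries an extension of $w$ with $|w(r)|\asymp w(|r|)$. For $|r|\le1$ in this sector, $\partial_r^2u=O(|r|^{-1/2})$. So $\partial_ru$ is bounded and $u-1=O(|r|)$. The claims for $W(r)=u(\eps r)/r$ follow by scaling.

\section{Local bounds on eigenfunctions}\label{appB}

We prove Lemma~\ref{reg}. Let $\chi_1,\chi_2$ be smooth cut-offs at scale $\rho$, supported in $\rho/4\le r\le4\rho$, with $\chi_2=1$ on a $c\rho$-neighbourhood of $\supp\chi_1$.

By \eqref{kin}, $T^j$ is a differential operator plus a differential operator times $T$. So for $|x-y|\ge c$ its kernel and all derivatives of it are $O(e^{-|x-y|})$, uniformly in $\delta\le2/\pi$. Consequently $\chi_1T^j(1-\chi_2)\psi$ is $O(\rho^{-s}M(\rho))$ in every Sobolev norm, for every $s$.

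Put $\mathsf D=(1+\rho p^2)^{1/2}$ and $S=\rho(T-E)+1$. As functions of $p$, they satisfy $\mathsf D\lesssim S$ and $\mathsf D\,|\nabla T|\lesssim S$. The eigenvalue equation gives
\[
S\chi_1\psi=(\rho W+1)\chi_1\psi+\rho[T,\chi_1]\chi_2\psi-\rho\chi_1T(1-\chi_2)\psi .
\]
In momentum space the commutator has the kernel $(T(p)-T(p-k))\hat\chi_1(k)$, up to a constant. Here $|T(p)-T(p-k)|\le|k|(|\nabla T(p)|+|k|)$, and $\hat\chi_1$ decays rapidly on the scale $1/\rho$. By Schur's test, $\mathsf D^{j+1}S^{-1}\rho[T,\chi_1]\mathsf D^{-j}$ is uniformly bounded. Therefore
\[
\|\mathsf D^{j+1}\chi_1\psi\|\lesssim\|\mathsf D^j\chi_2\psi\|+M(\rho).
\]
Induction on $j$ gives the first bound in (i). The second follows from $T\le p^2/2$ and the bound on the tails.

For (ii), let $\chi_1,\chi_2$ be radial and supported where $\pm(t-t_\pm)\ge c_0/4$. There $-q\gtrsim m_\pm:=m(r_\pm)$, by Lemma~\ref{fact}. Test the equation $(p^2-2v)\psi=\delta^2T^2\psi$ against $\chi_1^2\psi$. Hardy's inequality in the channel, together with (i), gives
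\[
m_\pm\|\chi_1\psi\|^2\lesssim\|\chi_2\psi\|^2+\|\chi_1\psi\|\,M(\rho).
\]
A first application shows that $\|\chi_1\psi\|^2\lesssim M(\rho)^2/m_\pm$. Use this for $\chi_2$ and apply the inequality once more. This yields $\|\chi_1\psi\|\lesssim M(\rho)/m_\pm$.\qed

\end{document}
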